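# Spectral gap for the Robin Laplacian on convex planar domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Laplacian with Robin parameter $\alpha>0$ on a bounded convex planar domain of diameter $d$. We prove that the difference of its first two eigenvalues is at least $c/d^2$, where $c>0$ depends neither on the domain nor on $\alpha$. More precisely, we determine this difference up to absolute constants in terms of an explicit geometric length. For domains with two perpendicular axes of symmetry we obtain the optimal constant $c=\pi^2$. The proofs use the Dirichlet form weighted by the first eigenfunction. They do not use log-concavity, which is known to fail.

## 1. Introduction

The spectral gap $\lambda_2-\lambda_1$ of the Laplacian on a convex domain of diameter $d$ is well understood for the two classical boundary conditions. In the Neumann case it is at least $\pi^2/d^2$ [PW]. In the Dirichlet case the order $d^{-2}$ was found in [SWYY]. The optimal bound $3\pi^2/d^2$ was proved first for doubly symmetric planar domains [BM], [Da], and later in general [AC]. The general Dirichlet results rest on log-concavity of the first eigenfunction.

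Much less is known for the Robin condition with parameter $\alpha>0$, which interpolates between these two. Smits [Sm, Section 4] conjectured that the gap increases with $\alpha$, see also [La, Conjecture A]. Andrews, Clutterbuck and Hauer [ACH1] conjectured that it is at least the gap of an interval of length $d$. Either statement would give the lower bound $\pi^2/d^2$. There are results for intervals with potentials [ACH2], [AK], and for boxes and balls [Sm], [La], [DS].

The bound $\pi^2/d^2$ also holds whenever the first eigenfunction is log-concave [ACH1]. This is the case on sufficiently smooth uniformly convex domains once $\alpha$ exceeds a threshold depending on the domain [CF], [YZ]. In general, however, even the superlevel sets of the first eigenfunction need not be convex [ACH1]. For $\alpha<0$ the gap can be arbitrarily small at fixed diameter [Ki]. This leaves the question whether for $\alpha>0$ the diameter controls the gap at all. To our knowledge, no positive lower bound in terms of $d$ and $\alpha$ has been proved for general convex planar domains.

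In this paper we answer this question in the plane, uniformly in $\alpha$. We first fix the notation.

Let $D\subset\mathbf R^2$ be a bounded convex domain of diameter $d$ and let $\alpha>0$. We write $z=(x,y)$ for points, $\sigma$ for arc length, $\nu$ for the outer normal and $\|\cdot\|$ for the norm in $L^2(D)$. The Robin problem
$$-\Delta\varphi=\lambda\varphi\ \text{ in }D,\qquad \partial_\nu\varphi+\alpha\varphi=0\ \text{ on }\partial D$$
is defined by the form
$$Q(u)=\int_D|\nabla u|^2+\alpha\int_{\partial D}u^2\,d\sigma,\qquad u\in H^1(D).$$
It has eigenvalues $0<\lambda_1<\lambda_2\le\dots$ and orthonormal eigenfunctions $\varphi_n$, smooth in $D$, with $\varphi_1>0$. For $t>0$ we have
$$\lambda_n(tD,\alpha/t)=t^{-2}\lambda_n(D,\alpha).\tag{1.1}$$

**Theorem 1.1.** *There is an absolute constant $c>0$ such that for every bounded convex domain $D\subset\mathbf R^2$ and every $\alpha>0$,*
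$$\lambda_2-\lambda_1\ge \frac{c}{d^2}.$$

This follows from a two-sided estimate. In the Dirichlet case, Jerison [Je] found the length scale of the low eigenfunctions of a convex planar domain, see also [GJ]. We need a Robin version of his length.

Let $w$ be the minimal width of $D$, and choose any Cartesian coordinates in which $D\subset\{|y|<w/2\}$. Let $[x_-,x_+]$ be the projection of $\overline D$ on the $x$-axis, and let $h(x)$ be the length of the vertical section of $\overline D$ at $x$. For $\delta\ge0$ consider the interval
$$I(\delta)=\{x\in[x_-,x_+]:\ h(x)\ge w-\delta\}.$$
We define $L=L(D,\alpha)$ as the unique positive solution of
$$L=\left|I\!\left(\frac{w^2(w+1/\alpha)}{L^2}\right)\right|.\tag{1.2}$$
In Section 2 we check that $L$ is well defined and that $w\le L\le d$.

**Theorem 1.2.** *There is an absolute constant $c>0$ such that for every bounded convex domain $D\subset\mathbf R^2$ and every $\alpha>0$,*
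$$\frac{c}{L^2}\le\lambda_2-\lambda_1\le\frac{10^4}{L^2}.$$

In particular, the monotonicity proposed by Smits holds in the plane up to an absolute factor.

**Corollary 1.3.** *There is an absolute constant $C$ such that, for every bounded convex domain $D\subset\mathbf R^2$:*

*(a) if $0<\alpha\le\beta$, then $(\lambda_2-\lambda_1)(D,\alpha)\le C\,(\lambda_2-\lambda_1)(D,\beta)$;*

*(b) for every $\alpha>0$,*
$$\frac1{Cd^2}\le\lambda_2-\lambda_1\le C\left(\frac1{d^2}+\Big(\frac{\alpha}{dw(1+\alpha w)}\Big)^{2/3}\right).$$
*In (b) the order of the lower bound is attained by all rectangles, and that of the upper bound by all triangles.*

These results are proved in Section 4. The constant $c$ can be computed from the proof, but it is extremely small. Under symmetry we find the best constant. The proof is in Section 5.

**Theorem 1.4.** *Let $D\subset(-a,a)^2$ be a convex domain which is invariant under the reflections in the two coordinate axes. Then for every $\alpha>0$,*
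$$\lambda_2-\lambda_1\ge\frac{\pi^2}{4a^2}.$$
*In particular $\lambda_2-\lambda_1\ge\pi^2/d^2$, and $\pi^2$ cannot be replaced by a larger absolute constant.*

Our method comes from the work of Dyda and Kulczycki [DK] on stable processes, where log-concavity was not available either. They wrote the gap as a Dirichlet form weighted by $\varphi_1$, and they estimated this form by means of a Harnack inequality and unimodality of $\varphi_1$. We follow the same scheme.

The main new ingredient is Theorem 3.2. It is a Harnack inequality, with an absolute constant, on a convex set which carries half of the mass of every combination of $\varphi_1$ and $\varphi_2$. Chaining local Harnack inequalities along this set would lose a factor exponential in $L/w$. We avoid the loss by applying the weighted form a second time, to an explicit trial function, in the spirit of Moser's logarithmic estimate [Mo].

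We do not claim either of the two conjectures in its exact form, and we do not know whether Theorem 1.1 holds with $c=\pi^2$ for nonsymmetric domains. The argument is also specific to the plane, since it uses that the first Robin eigenvalue of an interval decreases with its length. Planar cross-sections have no such monotonicity. Indeed, for small $\alpha$ the first eigenvalue of a convex set $K$ is asymptotic to $\alpha|\partial K|/|K|$, and cutting a small corner off a square lowers this ratio.

## 2. Variational estimates

We begin with the classical ground state representation, which is the local counterpart of [DK, Theorem 1.1]. We need it only as an inequality, and then no boundary regularity of $\varphi_1$ is required.

**Lemma 2.1.** *For $u\in H^1(D)$ we have*
$$\int_D\varphi_1^2\,\big|\nabla(u/\varphi_1)\big|^2\le Q(u)-\lambda_1\|u\|^2.$$

*Proof.* First let $u$ be bounded, and put $\psi=\varphi_1+\varepsilon$ with $\varepsilon>0$. Then $u^2/\psi\in H^1(D)$ and
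$$\Big|\nabla u-\frac u\psi\nabla\varphi_1\Big|^2=|\nabla u|^2-\nabla\varphi_1\cdot\nabla\frac{u^2}{\psi}.$$
We test the equation for $\varphi_1$ with $u^2/\psi$ and use $\varphi_1/\psi\le1$ on $\partial D$. This gives
$$\int_D\Big|\nabla u-\frac u\psi\nabla\varphi_1\Big|^2\le Q(u)-\lambda_1\int_D\frac{\varphi_1}{\psi}u^2 .$$
Now let $\varepsilon\to0$ and apply Fatou's lemma. For unbounded $u$, truncate and apply Fatou's lemma again. ∎

Next we describe the geometry. The length in (1.2) scales in agreement with (1.1). Therefore, **except in Lemma 3.3, Corollary 3.4 and Section 5, we assume that $w=1$.**

The support function of $\overline D-\overline D$ is at least $1$, so this convex set contains $(0,1)$. After a horizontal translation we thus have $\{0\}\times[-\frac12,\frac12]\subset\overline D$. Hence
$$\overline D=\{x_-\le x\le x_+,\ -g_2(x)\le y\le g_1(x)\},\qquad h=g_1+g_2,$$
where $g_1,g_2$ are concave and $g_i\le g_i(0)=\frac12$. In particular
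$$g_i\ge\tfrac12-\delta\ \text{ on }I(\delta),\qquad \int_{I(\delta)}(|g_1'|+|g_2'|)\,dx\le2\delta.\tag{2.1}$$
With $\ell=x_+-x_-$, convexity also gives
$$1\le\ell\le d\le\sqrt2\,\ell,\qquad \ell/2\le|D|\le\ell,\qquad|\partial D|\le4\ell.\tag{2.2}$$

Since $h$ is concave, the function $\delta\mapsto|I(\delta)|$ is concave and nondecreasing. It equals $\ell$ for $\delta\ge1$. It is therefore continuous on $(0,\infty)$, equation (1.2) has exactly one solution, and
$$|I(s\delta)|\ge s\,|I(\delta)|,\qquad 0\le s\le1.\tag{2.3}$$
We put
$$m=\frac{\alpha}{1+\alpha},\qquad\delta_0=\frac1{mL^2},$$
so that $L=|I(\delta_0)|$. Then
$$\min(1,\delta_0)\,\ell\le L\le\ell,\qquad L\ge1.\tag{2.4}$$
The first inequality follows from (2.3). For the last one, note that $L<1$ would give $\delta_0>1$, and hence $L=\ell\ge1$.

Let $\mu(t)$ be the first Robin eigenvalue of an interval of length $t$, and let $\mu=\mu(1)$. Thus $\mu(t)=k^2$, where $0<k<\pi/t$ and $k\tan(kt/2)=\alpha$.

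**Lemma 2.2.** *We have $m\le\mu\le12m$, and $\mu/t\le\mu(t)\le\mu/t^2$ for $0<t\le1$.*

*Proof.* The second assertion follows from
$$\mu(t)=\min\Big\{t^{-2}\int_0^1v'^2+\alpha t^{-1}\big(v(0)^2+v(1)^2\big):\ \int_0^1v^2=1\Big\}.$$
The trial functions $1$ and $\sin\pi s$ give $\mu\le\min(2\alpha,\pi^2)\le(2+\pi^2)m$. By the Schwarz inequality,
$$v(s)^2\le\frac1m\Big(\alpha v(0)^2+\int_0^sv'^2\Big),\qquad0\le s\le1.\tag{2.5}$$
Integrating in $s$ we get $\mu\ge m$. ∎

We write $\rho(z)=\operatorname{dist}(z,\partial D)$.

**Lemma 2.3.** *For $u\in H^1(D)$ and $0<\eta\le1/2$ we have*
$$\int_Du_x^2+m\int_D(1-h(x))\,u^2\le Q(u)-\mu\|u\|^2,\tag{2.6}$$
$$\int_{D\cap\{\rho\le\eta\}}u^2\le\frac{8\eta}{m}\,Q(u).\tag{2.7}$$

*Proof.* By density we may take $u\in C^1(\overline D)$. We apply the definition of $\mu(h(x))$ on each vertical chord and integrate in $x$. Since $dx\le d\sigma$ on the boundary,
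$$Q(u)\ge\int_Du_x^2+\int_D\mu(h(x))\,u^2 .$$
Lemma 2.2 gives $\mu(h)-\mu\ge\mu(1/h-1)\ge m(1-h)$, and (2.6) follows.

If $\rho(z)\le\eta$, then some supporting line of $D$ is within distance $\eta$ of $z$. So the ray from $z$ in one of the four coordinate directions leaves $D$ within distance $2\eta$. Fix one such direction. On each chord parallel to it, apply (2.5) starting from the exit point, and integrate over the part of the chord within distance $2\eta$ of that point. Integration over all these chords gives at most $2\eta Q(u)/m$. Summing over the four directions we obtain (2.7). ∎

The next lemma provides trial functions whose Rayleigh quotient is close to $\mu$, uniformly in $\alpha$.

**Lemma 2.4.** *Let $0<\delta\le1/4$ and $t=1-2\delta$. There is a Lipschitz function $\chi:\mathbf R\to(0,1]$, with $\chi(y)\ge\cos(\pi y/t)$ for $|y|\le t/2$, which has the following property. If $f$ is Lipschitz on $\mathbf R$ and vanishes outside $I(\delta)$, then $\zeta(x,y)=f(x)\chi(y)$ satisfies*
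$$Q(\zeta)-\mu\|\zeta\|^2\le\int f'^2\,dx+144\,m\delta\int f^2\,dx+48\,m\delta\,\sup f^2 .$$

*Proof.* Let $k=\sqrt{\mu(t)}$ and
$$\chi(y)=\begin{cases}\cos ky,&|y|\le t/2,\\ \cos(kt/2)\,e^{-\alpha(|y|-t/2)},&|y|>t/2.\end{cases}$$
The lower bound on $\chi$ holds because $k<\pi/t$. The function $\chi$ is even and $C^1$. It satisfies $-\chi''\le k^2\chi$ almost everywhere and $\chi'=-\alpha\chi$ on $[t/2,\infty)$.

For $x\in I(\delta)$ we have $g_i(x)\ge t/2$ by (2.1). Integration by parts therefore gives
$$\int_{-g_2}^{g_1}\chi'^2\,dy+\alpha\chi(g_1)^2+\alpha\chi(g_2)^2=-\int_{-g_2}^{g_1}\chi\chi''\,dy\le k^2\int_{-g_2}^{g_1}\chi^2\,dy .$$
Moreover,
$$\alpha\chi(g_i)^2\le\alpha\cos^2(kt/2)=k\sin(kt/2)\cos(kt/2)\le k^2/2 .$$
The function $\zeta$ vanishes on the vertical parts of $\partial D$, and $d\sigma\le(1+|g_i'|)\,dx$ on the two graphs. Using (2.1), $\chi\le1$ and $h\le1$, we obtain
$$Q(\zeta)\le k^2\|\zeta\|^2+\int f'^2\,dx+k^2\delta\sup f^2 .$$
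Finally $\|\zeta\|^2\le\int f^2dx$, and Lemma 2.2 gives $k^2\le\mu(1-2\delta)^{-2}\le\mu(1+12\delta)$. Hence $k^2-\mu\le144m\delta$ and $k^2\le48m$. ∎

**Proposition 2.5.** *We have $\mu\le\lambda_1<\lambda_2\le\mu+10^4L^{-2}$.*

*Proof.* The first inequality follows from (2.6).

Let $\delta=\min(\delta_0,1/4)$ and $I=I(\delta)$. Then $m\delta\le L^{-2}$, and $|I|\ge L/4\ge1/4$ by (2.3) and (2.4). Let $f$ belong to the span of the first two Dirichlet eigenfunctions of $I$, extended by zero. Then
$$\int f'^2\le\frac{64\pi^2}{L^2}\int f^2,\qquad\sup f^2\le\frac4{|I|}\int f^2\le16\int f^2 .$$
The function $\zeta$ of Lemma 2.4 satisfies $\|\zeta\|^2\ge\frac t2\int f^2\ge\frac14\int f^2$. Therefore
$$Q(\zeta)-\mu\|\zeta\|^2\le4(64\pi^2+144+768)L^{-2}\|\zeta\|^2\le10^4L^{-2}\|\zeta\|^2$$
on a two-dimensional space of functions $\zeta$. The min-max principle completes the proof. ∎

## 3. Harnack inequality and unimodality for $\varphi_1$

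From now on $C$ denotes an absolute constant, which may change from line to line. We fix $\eta=10^{-7}$ and let $V$ be the span of $\varphi_1$ and $\varphi_2$. We first construct the set on which the Harnack inequality will hold.

**Lemma 3.1.** *Assume that $\delta_0\le8$. There are an open convex set $G\subset D$ and a Lipschitz function $\zeta$ on $D$ such that, with $G'=G+B(0,\eta/4)$:*

*(i) $\operatorname{diam}G\le CL$ and $\operatorname{dist}(G,\partial D)\ge\eta/2$;*

*(ii) $\int_Gu^2\ge\frac12\|u\|^2$ for every $u\in V$;*

*(iii) $\eta^2/2\le\zeta\le1$ on $G'$, and $Q(\zeta)-\lambda_1\|\zeta\|^2\le C/L$.*

*Proof.* Let $u\in V$ with $\|u\|=1$, so that $Q(u)\le\lambda_2$. By Proposition 2.5 and Lemma 2.2,
$$\lambda_2\le(12+10^4\delta_0)\,m\le10^5m.$$
Lemma 2.3 and Proposition 2.5 now give
$$\int_{D\cap\{\rho\le\eta\}}u^2\le\frac1{10},\tag{3.1}$$
$$\int_Du_x^2+m\int_D(1-h)u^2\le\frac{10^4}{L^2}.\tag{3.2}$$
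We distinguish two cases.

*Case 1: $\delta_0>10^{-13}$.* Then $m\le CL^{-2}$, and $\ell\le CL$ by (2.4). Put
$$G=\{z\in D:\rho(z)>\eta\},\qquad\zeta=1-m+m\rho .$$
The set $G$ is convex, (i) follows from (2.2), and (ii) follows from (3.1). We have $\rho\le\zeta\le1$ in $D$ and $\rho\ge3\eta/4$ on $G'$. Since $\alpha(1-m)=m$, (2.2) yields
$$Q(\zeta)= m^2|D|+m(1-m)|\partial D|\le4m\ell\le C/L .$$
This proves (iii).

*Case 2: $\delta_0\le10^{-13}$.* Put $\delta=10^5\delta_0\le\eta/10$ and $I(\delta)=[p,q]$. By (2.3),
$$L\le q-p\le10^5L,\qquad m\delta=10^5L^{-2}.$$
By (2.1), $D$ contains the rectangle $(p,q)\times(-\frac12+\delta,\frac12-\delta)$. Since $L\ge1$, the smaller rectangle
$$G=(p+\eta L,\ q-\eta L)\times(-\tfrac12+\eta,\ \tfrac12-\eta)$$
satisfies (i).

To prove (ii) we split $D\setminus G$ into three parts. Where $x\notin[p,q]$ we have $m(1-h)\ge10^5L^{-2}$, so by (3.2) this part contributes at most $1/10$ to $\|u\|^2$. Where $|y|\ge\frac12-\eta$ we have $\rho\le\eta$, so by (3.1) this part also contributes at most $1/10$.

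What remains are two rectangles of horizontal side $\eta L$. For $|y|<\frac12-\eta$ we have
$$\sup_{p<x<q}u(x,y)^2\le\frac1{q-p}\int_p^qu^2dx+2\int_p^q|uu_x|\,dx\le\frac2L\int_p^qu^2dx+L\int_p^qu_x^2\,dx .$$
By (3.2), the two rectangles together contribute at most $2\eta(2+10^4)<1/10$. This proves (ii).

For (iii) we take $\zeta=f\chi$ from Lemma 2.4, with
$$f(x)=\min\big(1,\ L^{-1}\operatorname{dist}(x,\mathbf R\setminus[p,q])\big).$$
On $G'$ we have $f\ge3\eta/4$ and $|y|\le\frac12-\frac34\eta$. With $t=1-2\delta\ge1-\eta/5$, it follows that on $G'$
$$\chi(y)\ge\cos(\pi y/t)\ge1-2|y|/t\ge t-2|y|\ge\eta .$$
Hence $\eta^2/2\le\zeta\le1$ there. Since $\lambda_1\ge\mu$, Lemma 2.4 gives
$$Q(\zeta)-\lambda_1\|\zeta\|^2\le\frac2L+\frac{144\cdot10^{10}}{L}+\frac{48\cdot10^5}{L^2}\le\frac CL .\qquad∎$$

**Theorem 3.2.** *Assume that $\delta_0\le8$ and let $G$ be the set from Lemma 3.1. Then*
$$\sup_G\varphi_1\le C\inf_G\varphi_1 .$$

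*Proof.* The function $v=\log(\varphi_1/\zeta)$ is Lipschitz on $G'$, and there
$$\varphi_1^2|\nabla(\zeta/\varphi_1)|^2=\zeta^2|\nabla v|^2.$$
Lemma 2.1 with $u=\zeta$ and Lemma 3.1(iii) show that $\int_{G'}|\nabla v|^2\le C/L$. The set $G'$ has diameter at most $CL$ and lies in a strip of width $1$, so $|G'|\le CL$. The two powers of $L$ cancel in the Schwarz inequality, and we get
$$\int_{G'}|\nabla v|\le C.\tag{3.3}$$

Let $z_0\ne z_1$ be points of $G$. Put $z_s=(1-s)z_0+sz_1$ and $B=B(0,\eta/4)$. By convexity $z_s+B\subset G'$ for $0\le s\le1$. A given point belongs to $z_s+B$ only for $s$ in a set of measure at most $\eta/(2|z_1-z_0|)$. Hence
$$\int_B|v(z_1+z)-v(z_0+z)|\,dz\le|z_1-z_0|\int_0^1\Big(\int_{z_s+B}|\nabla v|\Big)ds\le\frac\eta2\int_{G'}|\nabla v| .$$
By (3.3) there is $z\in B$ with $|v(z_1+z)-v(z_0+z)|\le C$. The bounds on $\zeta$ then give
$$\varphi_1(z_1+z)\le C\varphi_1(z_0+z).$$

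The function $\varphi_1(x,y)e^{\sqrt{\lambda_1}\,r}$ of the three variables $(x,y,r)$ is positive and harmonic in $D\times\mathbf R$. We apply the classical Harnack inequality in the balls of radius $\eta/2$ centred at $(z_i,0)$. It shows that $\varphi_1(z_i+z)/\varphi_1(z_i)$ lies between two positive absolute constants for $i=0,1$. Therefore $\varphi_1(z_1)\le C\varphi_1(z_0)$. ∎

We now turn to symmetric domains. The use of a partial derivative of an eigenfunction as a trial function goes back to Payne [Pa] in the Dirichlet case. For the Robin ground state of regular polygons see [CC]. In our setting convexity gives the boundary term the right sign.

**Lemma 3.3.** *Let $D$ be a smooth bounded convex domain which is invariant under $x\mapsto-x$. Let $u$ be a Robin eigenfunction with eigenvalue $\lambda$ which is even in $x$ and nonnegative on $\partial D$. Then $v=\max(u_x,0)\mathbf 1_{\{x>0\}}$ is Lipschitz and*
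$$Q(v)\le\lambda\|v\|^2.$$

*Proof.* The function $u$ is smooth on $\overline D$ and $u_x=0$ for $x=0$, so $v$ is Lipschitz. Since $-\Delta u_x=\lambda u_x$, Green's formula gives
$$Q(v)-\lambda\|v\|^2=\int_{\partial D}v\,(\partial_\nu u_x+\alpha u_x)\,d\sigma .\tag{3.4}$$

Parametrize $\partial D$ clockwise by arc length, and denote the derivative along $\partial D$ by a prime. Write $\nu=(\sin\theta,\cos\theta)$. Then the unit tangent is $(\cos\theta,-\sin\theta)$ and $\kappa=\theta'\ge0$. By symmetry and convexity, $\sin\theta\ge0$ where $x>0$. The equation and the boundary condition give
$$\partial_\nu u_x=(u_y)'-\lambda u\sin\theta,\qquad u_x\sin\theta+u_y\cos\theta=-\alpha u .$$

Let $\Gamma$ be one of the open arcs which make up $\partial D\cap\{v>0\}$. On $\Gamma$ we have
$$0\le v\sin\theta\le v\sin\theta+\alpha u=-u_y\cos\theta .$$
Hence $\cos\theta\ne0$ and $|v\tan\theta|\le|u_y|$ on $\Gamma$. In particular $v^2\tan\theta\to0$ at both ends of $\Gamma$. We also have on $\Gamma$
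$$u_y=-v\tan\theta-\frac{\alpha u}{\cos\theta},\qquad u'=\frac v{\cos\theta}+\alpha u\tan\theta .$$
Differentiating the first formula and inserting the second, we obtain
$$v(\partial_\nu u_x+\alpha u_x)=-\frac12(v^2\tan\theta)'-\frac{\kappa v^2}{2\cos^2\theta}-\alpha v^2\tan^2\theta-uv\sin\theta\Big(\lambda+\frac{\alpha^2+\alpha\kappa}{\cos^2\theta}\Big).$$
The right-hand side is at most $-\frac12(v^2\tan\theta)'$. Integrating over compact subarcs which exhaust $\Gamma$, we see that the contribution of $\Gamma$ to (3.4) is nonpositive. ∎

**Corollary 3.4.** *For $D$ as in Lemma 3.3, the function $\varphi_1(x,y)$ is even in $x$ and nonincreasing in $|x|$.*

*Proof.* Since $\lambda_1$ is simple and $\varphi_1>0$, the function $\varphi_1$ is even in $x$. Apply Lemma 3.3 to $u=\varphi_1$. The inequality $Q(v)\le\lambda_1\|v\|^2$ forces $v$ to be a multiple of $\varphi_1$. As $v$ vanishes for $x<0$, we get $v=0$. ∎

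## 4. Spectral gap for convex planar domains

We will use the Payne–Weinberger inequality [PW]. If $G\subset\mathbf R^2$ is a bounded convex domain and $F\in H^1(G)$ has mean value $F_G$, then
$$\int_G(F-F_G)^2\le\frac{(\operatorname{diam}G)^2}{\pi^2}\int_G|\nabla F|^2.\tag{4.1}$$

*Proof of Theorem 1.2.* By scaling we assume that $w=1$. The upper bound follows from Proposition 2.5. For the lower bound we consider two cases.

*Case 1: $\delta_0>8$.* Then $L=\ell$ and $m<1/(8\ell^2)\le1/8$, so $\alpha\le2m$. The constant trial function and (2.2) give
$$\lambda_1\le\alpha\frac{|\partial D|}{|D|}\le16m\le\frac2{\ell^2}.$$
On the other hand, $\lambda_2$ is at least the first positive Neumann eigenvalue. By (4.1) and (2.2), $\lambda_2\ge\pi^2/d^2\ge4/\ell^2$. Hence $\lambda_2-\lambda_1\ge2/L^2$.

*Case 2: $\delta_0\le8$.* Let $G$ be the set from Lemma 3.1. The function $F=\varphi_2/\varphi_1$ is smooth on $\overline G$. The function $u=\varphi_2-F_G\varphi_1$ belongs to $V$, and $\|u\|^2=1+F_G^2\ge1$. By Lemma 3.1(i)–(ii), (4.1) and Theorem 3.2,
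$$\frac12\le\int_G(F-F_G)^2\varphi_1^2\le CL^2\,\sup_G\varphi_1^2\int_G|\nabla F|^2\le CL^2\int_G\varphi_1^2|\nabla F|^2 .$$
By Lemma 2.1 applied to $\varphi_2$, the last integral is at most $\lambda_2-\lambda_1$. ∎

*Proof of Theorem 1.1.* This follows from Theorem 1.2, because $L\le d$. ∎

*Proof of Corollary 1.3.* The right-hand side of (1.2) is nonincreasing both in $L$ and in $\alpha$. Hence $L(D,\alpha)$ is nonincreasing in $\alpha$, and (a) follows from Theorem 1.2.

For (b) let $w=1$. By (2.4),
$$\min\big(\ell,(\ell/m)^{1/3}\big)\le L\le\ell .$$
Together with (2.2) and Theorem 1.2 this gives both bounds. For a rectangle $h\equiv1$, so $L=\ell$. For a triangle a longest side is horizontal and $|I(\delta)|=\min(1,\delta)\,\ell$, so $L=\min(\ell,(\ell/m)^{1/3})$. ∎

## 5. Spectral gap for doubly symmetric domains

**Proposition 5.1.** *Let $D$ be a smooth bounded convex domain which is invariant under the reflections in the two coordinate axes. Then $\lambda_2$ has an eigenfunction which is odd in $x$ or odd in $y$.*

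*Proof.* The two reflections commute and preserve the eigenspace of $\lambda_2$. So there is an eigenfunction $u$ which is even or odd in each variable. We only need to treat the case when it is even in both.

We claim that $u$ does not change sign on $\partial D$. Suppose that $u(P)>0>u(R)$ for some $P,R\in\partial D$. Then also $u(-P)>0>u(-R)$. By Courant's nodal theorem the sets $\{u>0\}$ and $\{u<0\}$ are connected. Thus $P$ and $-P$ are joined through $D$ by an arc on which $u>0$, while $R$ and $-R$ are joined by an arc on which $u<0$. The two pairs of points separate each other on $\partial D$, so the arcs meet. This contradiction proves the claim.

We may therefore assume that $u\ge0$ on $\partial D$. Let $v$ be the function from Lemma 3.3. If $v=0$, then $u$ is nonincreasing in $|x|$, so $u\ge0$ in $D$. This is impossible because $u\perp\varphi_1$.

Hence $\tilde v(x,y)=v(x,y)-v(-x,y)$ is nonzero. It is odd in $x$, so it is orthogonal to $\varphi_1$. By Lemma 3.3 it satisfies $Q(\tilde v)\le\lambda_2\|\tilde v\|^2$. It is therefore an eigenfunction for $\lambda_2$. ∎

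*Proof of Theorem 1.4.* *Step 1.* Assume that $D$ is smooth. By Proposition 5.1, after exchanging the axes if necessary, we may take $\varphi_2$ odd in $x$. Then $F=\varphi_2/\varphi_1$ vanishes for $x=0$. Consequently, on every segment $(0,r)\times\{y\}\subset D$,
$$\int_0^rF_x^2\,dx\ge\frac{\pi^2}{4r^2}\int_0^rF^2\,dx\ge\frac{\pi^2}{4a^2}\int_0^rF^2\,dx .\tag{5.1}$$
By Corollary 3.4, for fixed $y$ and $s>0$ the set $\{x>0:(x,y)\in D,\ \varphi_1^2(x,y)>s\}$ is empty or an interval $(0,r)$. We apply (5.1) on this interval and integrate in $s$ and $y$. By symmetry and Lemma 2.1 we obtain
$$\lambda_2-\lambda_1\ge\int_D\varphi_1^2F_x^2\ge\frac{\pi^2}{4a^2}\int_D\varphi_1^2F^2=\frac{\pi^2}{4a^2}.$$

*Step 2.* For general $D$, convolve its support function on the circle with smooth nonnegative even approximate identities, and add $1/j$. This gives smooth convex domains $D_j$ with the same symmetries, which converge to $D$ in the Hausdorff distance. In particular $D_j\subset(-a_j,a_j)^2$ with $a_j\to a$. It is enough to show that $\lambda_n(D_j)\to\lambda_n(D)$.

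Let $N$ and $N_j$ be the Minkowski functionals of $D$ and $D_j$. The maps $T_j(z)=zN(z)/N_j(z)$ send $D$ onto $D_j$ and are uniformly bi-Lipschitz. By convexity $\nabla N_j\to\nabla N$ wherever $N$ is differentiable. So the derivatives of $T_j$ tend to the identity outside countably many rays.

Transplant the forms and the $L^2$ norms to $D$ by $T_j$. Their coefficients are uniformly bounded and uniformly positive, and they converge to those of $Q$ and $\|\cdot\|^2$ almost everywhere in $D$ and on $\partial D$. The min-max principle and dominated convergence give $\limsup\lambda_n(D_j)\le\lambda_n(D)$. The first $n$ transplanted eigenfunctions are then bounded in $H^1(D)$. Along a subsequence they converge weakly in $H^1(D)$, and strongly in $L^2(D)$ and $L^2(\partial D)$, to an orthonormal system. Weak lower semicontinuity and the min-max principle give $\liminf\lambda_n(D_j)\ge\lambda_n(D)$.

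*Step 3.* The smallest admissible $a$ satisfies $2a\le d$, so $\lambda_2-\lambda_1\ge\pi^2/d^2$. For the rectangle $(-a,a)\times(-b,b)$ with $b\le a$, the gap tends to the Neumann gap $\pi^2/(4a^2)$ as $\alpha\to0$. Since $d\to2a$ as $b\to0$, the constant $\pi^2$ is optimal. ∎
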